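\documentclass[centertags,leqno,11pt]{article}
\usepackage{amsmath,amssymb,theorem,fullpage,titlesec}
\titleformat{\subsection}[runin]{\normalfont\bfseries}{\thesubsection.}{3pt}{}
\theoremstyle{change}
{\theorembodyfont{\slshape}
\newtheorem{thm}{Theorem.}[subsection]
\newtheorem{prop}[thm]{Proposition.}
\newtheorem{lem}[thm]{Lemma.}
\newtheorem{cor}[thm]{Corollary.}}
{\theorembodyfont{\rmfamily}\newtheorem{rem}[thm]{Remark.}}
\newcommand{\proof}{\noindent{\bf Proof:\ }}
\newcommand{\Endproof}{\hspace*{\fill}$\Box$\vspace{1ex}}
\newcommand{\FF}{\mathbb F}\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}\newcommand{\PP}{\mathbb P}
\newcommand{\cA}{\mathcal A}\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}\newcommand{\cV}{\mathcal V}
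\newcommand{\bG}{\mathbf G}\newcommand{\bU}{\mathbf U}
\newcommand{\GL}{{\rm GL}}\newcommand{\SL}{{\rm SL}}
\newcommand{\SU}{{\rm SU}}\newcommand{\U}{{\rm U}}
\newcommand{\PSL}{{\rm PSL}}\newcommand{\PSU}{{\rm PSU}}
\newcommand{\GaU}{\Gamma{\rm U}}
\DeclareMathOperator{\Aut}{Aut}\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Ind}{Ind}\DeclareMathOperator{\Cor}{cor}
\DeclareMathOperator{\sgn}{sgn}\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Gal}{Gal}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\im}{im}
\numberwithin{equation}{section}

\title{On embedding problems with special linear kernel}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\begin{abstract}
For every prime power $q$ and all large $n$, we realize $\SL_n(\FF_q)$ and $\SU_n(\FF_q)$ regularly over every field, and we solve regularly all weakly solvable embedding problems with these kernels over global fields.
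\end{abstract}
\tableofcontents

\section*{Introduction}

Let $K$ be a field with separable closure $K_s$ and absolute Galois group $G_K$. A finite embedding problem over $K$ is a pair of surjections $G_K\to\bar E$ and $E\to\bar E$ with $E$ finite. Its kernel is the kernel of $E\to\bar E$. A {\it weak solution} is a lift $G_K\to E$, and a {\it proper solution} is a surjective lift. A {\it regular solution} is a lift $G_{K(t)}\to E$ which maps $G_{K_s(t)}$ onto the kernel. Over a Hilbertian field, regular solutions specialize to proper ones. The basic question is:\\

\noindent{\it Does every finite embedding problem with a weak solution have a regular solution?}\\

\noindent For $\bar E=1$ this is the regular inverse Galois problem. A positive answer in general is equivalent to a conjecture of D\`ebes and Deschamps \cite{DD}. It is known over large fields \cite{Po} and open over $\QQ$.

Following a question of Thompson, one may fix $\FF_q$ and consider groups of Lie type of large rank. V\"olklein \cite{V1} realized general linear groups in this range. For special linear groups the difficulty lies in the arithmetic determinant. Dettweiler \cite{De} controlled it for $n$ odd and $q\equiv5\bmod 8$. Dettweiler and Reiter \cite{DR} then proved that $\SL_n(\FF_q)$ occurs regularly over $\QQ(t)$ for odd $q>3$ and $n>8\varphi(q-1)+11$. Further series of groups $\PSL_n(\FF_q)$ and $\PSU_n(\FF_q)$ over $\QQ$ are given by Nesterov \cite{Ne}. Embedding problems with simple kernel are usually treated with Matzat's GAR-realizations (\cite{MM}, Chap.~IV), which V\"olklein \cite{V2} found for certain linear and unitary groups. That method needs a kernel with trivial centre, and even for $\PSL_n(\FF_q)$ a GAR-realization over $\QQ$ need not exist (Rem.~\ref{remreal}).

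We answer the question over global fields for special linear and special unitary kernels of large rank, with no condition on $q$ (cf.~Thm.~\ref{thmmain}, its corollary, and Thm.~\ref{thmsimple}):\\

\noindent{\bf Theorem:} {\it For every prime power $q$ there is a number $n_0(q)$ with the following property. Let $n\ge n_0(q)$, and let $G$ be $\SL_n(\FF_q)$, $\SU_n(\FF_q)$, or a quotient of one of them by a central subgroup.
\begin{enumerate}
\item[(a)] The group $G$ occurs regularly as Galois group over $K(t)$ for every field $K$.
\item[(b)] A finite embedding problem with kernel $G$ over a global field has a regular solution if and only if it has a weak solution.
\item[(c)] If $G$ is simple, this is the case if and only if the problem is weakly solvable at each real place. That condition is automatic unless $G=\PSL_n(\FF_q)$ with $n$ even and $q$ an odd square.
\end{enumerate}}

In particular, a finite group is a Galois group over $\QQ$ if all its composition factors are simple groups as above, other than the exceptions in (c) (Cor.~\ref{corcomp}).

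The number $n_0(q)$ depends neither on the field nor on the embedding problem. The value given by the proof is very large, so for $K=\QQ$, $\bar E=1$ and odd $q>3$ the bound of \cite{DR} remains better. Over arbitrary fields we prove (b) only in the cases listed in Cor.~\ref{cormain}.

As in \cite{DR}, we take the cohomology of a sheaf with finite monodromy and have to control a determinant. We do not compute this determinant. The sheaf lives on a family of Godeaux--Serre surfaces \cite{Se}, over which the determinant of its cohomology is an unknown constant. We pass to those surfaces which contain a suitable curve. The curve splits off a constant summand, and this summand can be chosen so as to correct both the rank and the determinant. The monodromy of the complement is found with Lefschetz theory and a theorem of Guralnick and Saxl, which depends on the classification of finite simple groups.

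\section{Notation and preliminary results}

All homomorphisms, actions and crossed homomorphisms of profinite groups are continuous.

\subsection{Linear and unitary groups}\label{secgroups} (\cite{KL}, \cite{GS})
Let $q$ be a power of the prime $p$ and let $\epsilon=\pm1$. Put $R=\FF_q\times\FF_q$ if $\epsilon=1$ and $R=\FF_{q^2}$ if $\epsilon=-1$. Let $x\mapsto\bar x$ be the nontrivial $\FF_q$-automorphism of $R$, and let $A$ be the group of ring automorphisms commuting with it. The group $M=\{x\in R\mid x\bar x=1\}$ is cyclic of order $m=q-\epsilon$. A {\it constant} is a number depending only on $q$ and $\epsilon$.

A {\it space} is a finitely generated $R$-module with a perfect hermitian form $h$. It has an orthonormal basis. Let $\U_n$ be the isometry group of $R^n$, and let $\GaU_n=\U_n\rtimes A$ be the group of semi-isometries. The kernel $S=\SU_n$ of $\det:\U_n\to M$ is $\SL_n(\FF_q)$ for $\epsilon=1$ and $\SU_n(\FF_q)$ for $\epsilon=-1$. For $n\ge7$ it is the universal central extension of a simple group $\bar S$. All its quotients by central subgroups have automorphism group $\GaU_n/M$, and $\Out(\bar S)=(M/M^n)\rtimes A$.

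We use the following case of \cite{GS}, Thm.~7.1.

\begin{thm}\label{thmGS}
Let $n\ge150$, and let $G\le\GL_n(\overline\FF_p)$ be finite, irreducible and primitive, preserving no tensor decomposition. Suppose that a nonscalar element of $G$ has an eigenspace of codimension at most $6$. Then $G$ has a normal subgroup which is a group $\SL$, $\SU$, ${\rm Sp}$ or $\Omega$ in its natural representation, or an alternating group acting on the deleted permutation module.
\end{thm}

\subsection{Regular actions} (\cite{FJ})
Call an action of $G_K$ on a finite group $G$ {\it regular} if there is a crossed homomorphism $z:G_{K(t)}\to G$ which is surjective on $G_{K_s(t)}$. Let $\psi$ be a weak solution of an embedding problem with kernel $G$. If conjugation through $\psi$ is a regular action on $G$, then $\gamma\mapsto z(\gamma)\psi(\gamma)$ is a regular solution.

\begin{rem}\label{remvar}
If $K$ is infinite or $G$ is perfect, then $K(t)$ may be replaced by $K(t_1,\dots,t_r)$ in this definition. For infinite $K$, restrict to a general line and use Bertini's theorem. For finite $K$, let $K'/K$ be a finite extension which trivializes the action. Since $K(t)$ is Hilbertian, we can specialize the $t_i$ into $K(t)$ so that $G_{K'(t)}$ still maps onto $G$. The image of $G_{K_s(t)}$ is then normal with cyclic quotient, hence equal to $G$.

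In particular, for $G=S$ a finite field $K$ may be replaced by the infinite field $K(u)$.
\end{rem}

\subsection{Twisted sheaves and their determinants}\label{sectwist}
A {\it twisting datum} over $K$ consists of a homomorphism $a:G_K\to A$ and an extension
$$1\to M\to\cG\to G_K\to1$$
in which $G_K$ acts on $M$ through $a$. Let $\delta\in H^2(K,M)$ be its class.

A {\it twisted sheaf} on a connected $K$-scheme $X$ is a space with an action of $\pi_1(X)\times_{G_K}\cG$ by semi-isometries, such that $(\gamma,g)$ is $a(g)$-semilinear and $M$ acts by scalar multiplication. Equivalently, it is a lisse sheaf of spaces on $X_{K_s}$ with such an action of $\cG$, covering the Galois action. Hence if $f$ is a smooth proper family of surfaces and $\cF$ is a twisted sheaf, then $R^2f_*\cF(1)$ with the cup product form is again a twisted sheaf. For $X={\rm Spec}\,K$ we speak of {\it twisted spaces}, and in rank one of {\it twisted lines}.

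Let $P(K)$ be the group of pairs $(N,\eta)$, where $N\in\ZZ$ is called the rank and $\eta\in H^1(\cG,M)$ restricts to $x\mapsto x^N$ on $M$. By the inflation-restriction sequence, the classes of rank $0$ form $H^1(K,M)$, and the rank $N$ occurs if and only if $N\delta=0$.

In an orthonormal basis of a twisted space $V$, an element $g$ acts as $u_g\,a(g)$ with $u_g$ unitary. The crossed homomorphism $g\mapsto\det u_g$ defines a class $[V]\in P(K)$, which is additive in orthogonal sums. Rescaling a basis vector changes $\det u_g$ by an arbitrary coboundary. Every class of rank one comes from a twisted line. In the same way, a twisted sheaf with geometrically trivial determinant on a geometrically connected variety has a class in $P(K)$.

An action $G_K\to\Aut(S)=\GaU_n/M$ defines by pullback a twisting datum and a twisted space $V_0=R^n$. Here $\delta=0$ if and only if the action lifts to $\GaU_n$.

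\begin{lem}\label{lemred}
Suppose that a smooth $K$-rational variety $T$ carries a twisted sheaf of rank $n$ with geometric monodromy group $\SU_n$ and class $[V_0]$. Then the action of $G_K$ on $S$ is regular.
\end{lem}
\proof Let $\rho$ and $\rho_0$ be the actions on the sheaf and on $V_0$. Choose an orthonormal basis in which their determinants are equal as crossed homomorphisms. Then $z(\gamma)=\rho(\gamma,g)\rho_0(g)^{-1}$ lies in $S$ and is independent of $g$. It is a crossed homomorphism on $\pi_1(T)$ which is surjective on the geometric fundamental group. Now use Rem.~\ref{remvar}.\Endproof

Let $L$ be an \'etale $K$-algebra and $\Lambda$ a twisted line over $L$, that is, one over each factor. Induction gives a twisted space $\Ind_{L/K}\Lambda$ of rank $[L:K]$. Such spaces and their classes are called {\it monomial}. The next result is proved in the Appendix.

\begin{prop}\label{propmono}
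There is a constant $N_0$ such that a class $x\in P(K)$ of rank at least $N_0$ is monomial in each of the following cases:
\begin{enumerate}
\item[(i)] $\delta=0$;
\item[(ii)] $K$ is global, and at each real place $x$ is a difference of classes of twisted spaces.
\end{enumerate}
\end{prop}

\subsection{Vanishing cycles}\label{secPL} (\cite{SGA7}, Exp.~XV)
Consider a proper flat family of surfaces over a henselian trait on which $p$ is invertible. Assume that it is smooth except for one ordinary double point $x$ of the geometric special fibre. Let $Y$ be the geometric generic fibre and $\cF$ a lisse sheaf of spaces on the family. Since $\cF$ is constant near $x$, the vanishing cycle defines a map
$$\vartheta:\cF_x\to H^2(Y,\cF(1)),\qquad \vartheta^*\vartheta=-2,$$
where $\vartheta^*$ is the adjoint. It is canonical up to sign, hence Galois equivariant up to a sign character. Specialization is bijective on $H^0$ and $H^1$, and it identifies $H^2$ of the special fibre with $\ker\vartheta^*$. Inertia acts through a character of order at most two, which is nontrivial if the total space is regular. Elements outside its kernel act by the involution
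$$s=1+\vartheta\vartheta^*,\qquad \det s=(-1)^{{\rm rk}\,\cF}.$$

\section{Construction of some twisted sheaves with large monodromy}

In this section $K$ is infinite and of characteristic different from $p$. We fix a twisting datum for which $\delta$ is split by a separable extension $F/K$ of degree at most $m^2$. Cohomology of varieties is always geometric.

\subsection{A sheaf of rank $6$}
Let $H=\U_6$, and let $H_0=\U_5$ be the stabilizer of the first basis vector. We have
\begin{equation}\label{eqvan}H^i(H,R^6)=0\qquad(i\le2).\end{equation}
For $m>1$ this holds because the central subgroup $M$ has order prime to $p$ and fixes no nonzero vector. For $m=1$ it is the known vanishing for the natural module of $\GL_6(\FF_2)$ and its dual \cite{Be}. The group
$$\cE=\{(u,g)\in\GaU_6\times\cG\mid u\text{ is }a(g)\text{-semilinear}\}\,/\,\{(x,x)\mid x\in M\}$$
is an extension of $G_K$ by $H$. A homomorphism $\pi_1(X)\to\cE$ over $G_K$ is the same as a structure of twisted sheaf on $R^6$.

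There is a twisted line over $F$, hence a section $G_F\to\cE$. The set $\cE/G_F$ consists of $[F:K]$ free $H$-orbits. Taking disjoint copies, we obtain an $\cE$-set $\Omega$ with exactly $4\cdot(m^2)!$ free $H$-orbits. The group $\cE$ acts semilinearly on the projective space $\PP$ over $K_s$ with coordinates indexed by $\Omega$. The fixed locus of every nontrivial element of $H$ has codimension at least $4$.

Invariants of a permutation group commute with base change from $\ZZ$. So there is a constant $d_0$ such that the invariant forms of degree $d_0$ embed $\PP/H$ and $\PP/H_0$. By descent, $\PP/H$ and its embedding are defined over $K$. Put
$$B=(\PP/H)\times\PP^1,\qquad \cM=\cO(1)\boxtimes\cO(1),$$
and let $B^\circ\subset B$ be the quotient of the locus where $H$ acts freely. The homomorphism $\pi_1(B^\circ)\to\cE$ defines a twisted sheaf $\cF$ of rank $6$ on $B^\circ$. Its pullbacks are also denoted by $\cF$.

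\begin{lem}\label{lemcurve}
Let $\Lambda$ be a twisted line over a finite separable extension $L/K$. There is a smooth projective geometrically connected curve $C_\Lambda\subset B^\circ_L$ with $H^0(C_\Lambda,\cF)\simeq\Lambda$. Its genus and its degrees with respect to the two factors of $B$ are constants, and its degree over $\PP^1$ is prime to $p$.
\end{lem}
\proof The twisted space $\Lambda^6$ gives a section $G_L\to\cE$ which normalizes $H_0$. By Hilbert~90 it makes $\PP$ a projective space over $L$. Put $w=\dim\PP$. Then $w-1$ general $H_0$-invariant forms of degree $d_0$ over $L$ cut out a smooth geometrically connected curve $\widetilde C$ in the free locus of $H$.

Let $g\in H\setminus H_0$ and let $x$ lie in the free locus. The points $x$ and $gx$ have different images in $\PP/H_0$, so they impose $2(w-1)>w$ conditions on the forms. Hence $\widetilde C\cap g\widetilde C=\emptyset$, and $\widetilde C/H_0$ embeds into $\PP/H$. On this curve $\cF$ has geometric monodromy group $H_0$, with invariants $\Lambda$.

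The variety of pairs (point of $\PP$, forms vanishing there) is $L$-rational and dominates the space of forms. We may therefore assume that $\widetilde C/H_0$ has an $L$-point. Fix a constant $b$, prime to $p$ and larger than twice the genus. By Riemann--Roch there is a function of degree $b$ on $\widetilde C/H_0$. Let $C_\Lambda$ be its graph.\Endproof

\subsection{The family of surfaces}
Put $Z=B\times\PP^1$, $Z^\circ=B^\circ\times\PP^1$ and $c=\dim Z-2$. Thus $\dim(Z\setminus Z^\circ)\le c-2$. Let $d$ be the degree of $\cM$ on the curves $C_\Lambda$. For $k\ge3$ consider the line bundles
$$\cL_i=\cA_i\boxtimes\cO(k)\qquad(i=1,\dots,c),$$
where $\cA_i=\cM^{d+3}$ for $i<c$, and where $\cA_c$ is either $\cM^{d+3}$ or $\cM^{d+3}\otimes(\cO\boxtimes\cO(1))$. Suppose that sections of the $\cL_i$ cut out a smooth surface containing a curve $C'=C_\Lambda\times\{u\}$. The self-intersection of $C'$ on this surface is
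$$\sigma=\deg N_{C'/Z}-\sum_i\deg\cL_i|_{C'},$$
a constant independent of $k$. Its values for the two choices of $\cA_c$ differ by $b$. We choose $\cA_c$ such that $p\nmid\sigma$.

Let $T\subset\prod_i\PP(H^0(Z,\cL_i))$ be the open set of equations which cut out a smooth surface $Y\subset Z^\circ$. Let $\cV$ be the twisted sheaf on $T$ with stalks $H^2(Y,\cF(1))$.

\begin{prop}\label{propfam}
\begin{enumerate}
\item[(i)] One has $H^i(Y,\cF)=0$ for $i\ne2$. If sections of $\cL_1,\dots,\cL_{c-1}$ cut out a smooth threefold $X\subset Z^\circ$, then $H^2(X,\cF)=0$.
\item[(ii)] The rank of $\cV$ is $n_k=\alpha k+\beta$, with constants $\alpha,\beta$.
\item[(iii)] The determinant of $\cV$ is geometrically trivial.
\end{enumerate}
\end{prop}
\proof The $H$-covers $\widetilde Y$ and $\widetilde X$ are complete intersections of ample divisors in $\PP\times\PP^1\times\PP^1$. By the weak Lefschetz theorem, $H$ acts trivially on their $\FF_p$-cohomology below the middle degree. So (i) follows from \eqref{eqvan}, the Hochschild--Serre spectral sequence and Poincar\'e duality.

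As $Y$ is proper and $\cF$ is lisse, $n_k=6\chi(Y)=6\chi(\widetilde Y)/|H|$. In the Chern class formula for $\chi(\widetilde Y)$, the integer $k$ occurs only as the coefficient of a class of square zero. This gives (ii).

The equations whose zero set meets $Z\setminus Z^\circ$ have codimension at least two. Each $\cL_i$ separates $2$-jets at one point, and $1$-jets at two points, of $Z^\circ$. A singularity at a given point imposes $c+3$ conditions, while $\dim Z=c+2$. Hence, outside codimension two, a singular member has exactly one singular point, which is an ordinary double point. By Section~\ref{secPL}, inertia there acts with determinant $1$. Now (iii) follows from purity, because a product of projective spaces is simply connected.\Endproof

\subsection{Splitting off a monomial space}

\begin{prop}\label{propsplit}
Let $W$ be a monomial twisted space of rank $N$ and let $k\ge N+4$. There is a smooth $K$-rational subvariety $T_W\subset T$ with an orthogonal decomposition
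$$\cV|_{T_W}\simeq\cV'\perp W.$$
If $n=n_k-N>150$, then the geometric monodromy group of $\cV'$ is $\SU_n$.
\end{prop}
\proof Until the last paragraph we use only $k\ge N+3$ and, for the monodromy, $n\ge150$.

{\it Step 1: The decomposition.} Write $W=\Ind_{L/K}\Lambda'$, and let $\Lambda$ be $\Lambda'$ with its form divided by $\sigma$. Apply Lemma~\ref{lemcurve} to each factor of $L$, and choose an embedding of ${\rm Spec}\,L$ into $\PP^1$. This gives a smooth curve $C\subset Z^\circ$ over $K$ with $H^0(C,\cF)=\Ind_{L/K}\Lambda$. Its $N$ geometric components lie in different fibres of $Z\to\PP^1$.

A smooth projective curve of degree $d$ is cut out as a scheme by forms of degree $d$ (\cite{Mu}). By interpolation on $\PP^1$, the sheaf $\cI_C\otimes(\cM^d\boxtimes\cO(N))$ is therefore globally generated. So $\cI_C\otimes\cL_i$ is the product of a globally generated sheaf and the cube of a very ample line bundle. In particular its sections separate jets on $Z^\circ\setminus C$ as in the previous proof. Along $C$, general sections have independent differentials, since the conormal bundle has rank $c+1$ and dependence is a condition of codimension two. Hence general sections of the $\cI_C\otimes\cL_i$ define smooth varieties
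$$C\subset Y\subset X\subset Z^\circ,$$
where $X$ is given by the first $c-1$ equations.

Let $T_W\subset T$ be the locus where $Y\supset C$. It is a nonempty open subset of a product of projective spaces over $K$. Over $T_W$, the Gysin map $H^0(C,\cF)\to H^2(Y,\cF(1))$ multiplies the hermitian form by $\sigma$. So it is injective with image $W$. Let $\cV'$ be the orthogonal complement and $V$ its stalk.

{\it Step 2: The vanishing cycles span $V$.} From now on we work over an algebraic closure of $K$. Fix a smooth $X$ as above, and let $G$ be the monodromy group on $V$ of the smooth surfaces $C\subset Y\subset X$. By Prop.~\ref{propfam}(iii) we have $G\le\SU(V)$, and it suffices to prove equality for one $X$.

Let $\widehat X$ be the blow-up of $X$ along $C$. The sections of $\cI_C\otimes\cL_c$ define a very ample linear system $Q$ on $\widehat X$. Each smooth $Y$ is isomorphic to its strict transform, which is a member of $Q$. The pairs (member of $Q$, singular point of it) form a projective bundle over $\widehat X$. Since $Q$ separates jets away from the exceptional divisor, the generic singular member has just one singular point, an ordinary double point. So the singular members form an irreducible hypersurface in $Q$, over which the bundle is generically radicial.

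Let $\cD$ be a decomposition group at the generic point of this hypersurface. By the above it maps onto the monodromy group $H$ of $\cF$. Section~\ref{secPL} gives a map $\vartheta:R^6\to H^2(Y,\cF(1))$ which is $\cD$-equivariant up to a sign character. Thus $\cD$ commutes with $s=1+\vartheta\vartheta^*$. As $Q$ is simply connected, the conjugates of $s$ generate $G$.

Take a generic pencil $f:X'\to\PP^1$ in $Q$, where $X'$ is the blow-up of $\widehat X$ along the base curve $\Delta$. By Prop.~\ref{propfam}(i) and Section~\ref{secPL}, we have $R^0f_*\cF=R^1f_*\cF=0$. Hence
$$H^2(X',\cF(1))=H^0(\PP^1,R^2f_*\cF(1)),$$
and this is the subspace of $H^2(Y,\cF(1))$ killed by all conjugates of $\vartheta^*$. On the other hand, the blow-up formula gives
$$H^2(X',\cF(1))=H^2(X,\cF(1))\oplus H^0(C,\cF)\oplus H^0(\Delta,\cF).$$
The first summand is zero. The third is zero because $\Delta$ is an intersection of two ample divisors and so has connected $H$-cover. The second restricts to $W$. Hence the conjugates of $\im\vartheta$ span $W^\perp=V$.

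The kernel of $\vartheta$ is $H$-stable, and $\vartheta$ is nonzero over each factor of $R$. So $\vartheta$ is injective and $\vartheta^*$ is surjective.

{\it Step 3: Irreducibility.} Extend scalars along a homomorphism $R\to\overline\FF_p$. This turns $V$ into a faithful $G$-module $\overline V$ of dimension $n$, and $R^6$ into the natural module $\rho$ of $H$. The module $\rho$ is irreducible and primitive. By Step~2,
\begin{equation}\label{eqrho}(s-1)\overline V\simeq\rho\otimes(\text{a sign character})\quad\text{as $\cD$-modules}.\end{equation}
A nonzero submodule of $\overline V$ is not killed by all conjugates of $\vartheta^*$. So it meets $\im\vartheta$ nontrivially, contains $\im\vartheta$ by \eqref{eqrho}, and equals $\overline V$. Thus $G$ is irreducible.

Suppose that $G$ preserves a tensor decomposition. An involution which interchanges two factors has no eigenspace of codimension less than $n/4$. So $G$ fixes each factor, and $\overline V=V_1\otimes V_2$ with $2\le\dim V_1\le\dim V_2$. If $s_1$ is not scalar, then all eigenspaces of $s_1\otimes s_2$ have codimension at least $\dim V_2>6$. Hence all conjugates of $s$ are scalar on $V_1$, contrary to irreducibility.

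{\it Step 4: If $G$ is primitive, then $G=\SU(V)$.} Write $\overline V^{\,1}=\overline V$, write $\overline V^{\,-1}$ for the dual, and let $(q')$ denote the Frobenius twist by a power $q'$ of $p$. Let $G_0$ be the normal subgroup given by Thm.~\ref{thmGS}. There is an isomorphism of $G_0$-modules
\begin{equation}\label{eqtwist}\overline V^{(q')}\simeq\overline V^{\,\epsilon'}.\end{equation}
Here $\epsilon'=1$ if $G_0=\SL_n(\FF_{q'})$, and $\epsilon'=-1$ if $G_0=\SU_n(\FF_{q'})$. In all other cases $(q',\epsilon')=(1,-1)$.

By Schur's lemma, \eqref{eqtwist} holds for $G$ up to a character. This character is trivial on $s$, whose eigenvalue $1$ has multiplicity greater than $n/2$. Hence it is trivial. Taking images of $s-1$ and using \eqref{eqrho}, we get $\rho^{(q')}\simeq\rho^{\epsilon'}$ as $H$-modules.

If $\epsilon=1$, the traces of $\rho$ generate $\FF_q$. No Frobenius twist of $\rho$ is dual to $\rho$, since the companion matrix of $x^6+x+1$ has trace zero while its inverse does not. If $\epsilon=-1$, the traces generate $\FF_{q^2}$ and $\rho^{(q)}$ is dual to $\rho$. In both cases we obtain $q'=q^j$ and $\epsilon'=\epsilon^j$ for some $j$. This excludes $(1,-1)$. Since $G_0\le\SU(V)$, comparison of orders gives $j=1$ and $G_0=\SU(V)$.

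{\it Step 5: Primitivity.} Suppose that $G$ permutes the summands of a nontrivial decomposition $\overline V=\bigoplus V_i$. It does so transitively, so $s$ moves some summand. The space $(s-1)\overline V$ is a direct sum over the orbits of $s$, and $\cD$ permutes these pieces. Since $\rho$ is primitive, only one piece is nonzero. It belongs to a pair of summands interchanged by $s$. Therefore $\dim V_i=6$. This proves the proposition if $6\nmid n$.

If $6\mid n$, add to $C$ one more component in a new fibre, and choose $X$ containing the enlarged curve. This is possible as $k\ge N+4$. By the case just treated, the surfaces containing the enlarged curve form a subfamily with monodromy group $\SU_{n-1}\le G$. The simple quotient of this group has order greater than $(n/6)!$, so the group stabilizes every $V_i$. This is impossible, since it has an irreducible constituent of dimension $n-1$.\Endproof

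Monomial spaces of arbitrarily large rank exist. So the first assertion of Prop.~\ref{propsplit} shows that $n_k$ is unbounded, that is, $\alpha>0$.

\section{Galois realizations and embedding problems}

\subsection{Special linear and special unitary kernels}

\begin{thm}\label{thmmain}
There is a number $n_0(q)$ such that, for $n\ge n_0(q)$, an action of $G_K$ on $S=\SL_n(\FF_q)$ or $S=\SU_n(\FF_q)$ is regular in each of the following cases:
\begin{enumerate}
\item[(i)] $K$ is a global field;
\item[(ii)] $K$ is arbitrary and the action lifts to a homomorphism $G_K\to\GaU_n$;
\item[(iii)] $K$ has characteristic $p$.
\end{enumerate}
\end{thm}
\proof By Rem.~\ref{remvar} we may assume that $K$ is infinite. Suppose first that its characteristic is not $p$. Consider the twisting datum and the twisted space $V_0$ defined by the action.

In case (ii) we have $\delta=0$. In case (i), only the part $M_0$ of $M$ of order prime to the characteristic contributes to $H^2(K,M)$. Over a separable extension of degree at most $m$, the module $M_0$ becomes a group of roots of unity, and $\delta$ becomes a Brauer class killed by $m$. Index and exponent agree over global fields. So $\delta$ is split by a separable extension of degree at most $m^2$, and Section~2 applies.

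Let $k$ be minimal with $N:=n_k-n\ge N_0$. For large $n$ we have $N<N_0+\alpha$, while $k$ tends to infinity with $n$. Choose $n_0(q)>\max(150,N_0)$ such that $k\ge N+4$ whenever $n\ge n_0(q)$, for both values of $\epsilon$.

The class $[\cV]$ is defined by Prop.~\ref{propfam}(iii). It is the class of the stalk of $\cV$ at any $K$-point of $T$. Hence Prop.~\ref{propmono} gives a monomial space $W$ with
$$[W]=[\cV]-[V_0].$$
The sheaf $\cV'$ of Prop.~\ref{propsplit} has class $[V_0]$ and geometric monodromy group $\SU_n$. Lemma~\ref{lemred} gives the claim.

In characteristic $p$ we use Lang's covering \cite{La}; for the trivial action compare \cite{St}. The group $S$ consists of the $\FF_p$-points of a connected semisimple group, the Weil restriction of $\SL_n$ or $\SU_n$ from $\FF_q$. On this group $\Aut(S)$ acts by $\FF_p$-automorphisms, which commute with $x\mapsto x^{-1}{\rm Frob}(x)$. Twisting gives a semisimple $K$-group $\bG$ and a geometrically connected torsor $\lambda:\bG\to\bG$ under $S$ with its given Galois action. There is a dominant morphism $\phi$ from an open subset of an affine space over $K$ to $\bG$, and $\bG(K)$ is dense (\cite{Bo}, 18.2 and 18.3). It suffices to find $g\in\bG(K)$ such that the pullback of $\lambda$ by the translate $g\phi$ is geometrically connected.

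Suppose there is none, and work over an algebraic closure. Let $\bar\lambda$ be the $\bar S$-cover induced by $\lambda$. Every proper normal subgroup of $S$ is central. Hence each translate $g^*\bar\lambda$, $g\in\bG(K)$, lies in one fixed finite Galois extension, namely the Galois closure of the separable algebraic part of the field extension defined by $\phi$. So there are only finitely many such translates, and $\bar\lambda$ is invariant under a dense set of translations.

Let $\bU$ be the unipotent radical of a Borel subgroup defined over $\FF_p$. The monodromy group of $\bar\lambda$ on $\bU$ is $\bU(\FF_p)$. So the monodromy group on a dense set of cosets $g\bU$ is a nontrivial $p$-group. But on a general fibre of $\bG\to\bG/\bU$ the monodromy group is normal in $\bar S$. This is a contradiction.\Endproof

\begin{cor}\label{cormain}
Let $n\ge n_0(q)$ and let $G$ be a quotient of $S$ by a central subgroup.
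\begin{enumerate}
\item[(i)] The group $G$ occurs regularly over $K(t)$ for every field $K$.
\item[(ii)] Suppose that $K$ is global, or has characteristic $p$, or that $\gcd(n,q-\epsilon)=1$. Then a finite embedding problem over $K$ with kernel $G$ has a regular solution if and only if it has a weak solution.
\item[(iii)] The groups $\GaU_n$ and $\Aut(\bar S)$ occur regularly over $\QQ(t)$.
\end{enumerate}
\end{cor}
\proof Every action on $G$ comes from an action on $S$, and regularity passes from $S$ to $G$. The trivial action gives (i).

If $\gcd(n,m)=1$, then $\delta=0$ because $n\delta=m\delta=0$. So in all cases of (ii), the action defined by a weak solution is regular. Conversely, a regular solution specializes to a weak one if $K$ is infinite, and over a finite field a weak solution always exists.

Finally, $\GaU_n=S\rtimes(M\rtimes A)$. The group $M\rtimes A$ is a split extension of abelian groups, so it occurs regularly over $\QQ(u)$ (\cite{FJ}, Chap.~16). Apply Thm.~\ref{thmmain}(ii) with $K=\QQ(u)$, and then Rem.~\ref{remvar}. This realizes $\GaU_n$ and its quotient $\Aut(\bar S)$.\Endproof

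\subsection{Simple kernels}
Call $\bar S$ {\it exceptional} if $\epsilon=1$, $n$ is even and $q$ is an odd square.

\begin{thm}\label{thmsimple}
Let $n\ge n_0(q)$. A finite embedding problem with kernel $\bar S$ over a global field has a regular solution if and only if it is weakly solvable at all real places. If $\bar S$ is not exceptional, then it always has a regular solution.
\end{thm}
\proof The condition is necessary, so assume that it holds. Since $\bar S$ has trivial centre, weak solutions correspond to lifts to $\Aut(\bar S)$ of the outer action
$$(b,a):G_K\to(M/M^n)\rtimes A.$$
By Cor.~\ref{cormain} it suffices to find such a lift. Let $M^\bullet$ be the complex $M\stackrel{n}{\to}M$ in degrees $0$ and $1$, with Galois action given by $a$. A $2$-cocycle of $M^\bullet$ amounts to an extension $\cG$ together with a crossed homomorphism $\eta:\cG\to M$ which is the $n$-th power on $M$. In the exact sequence
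$$H^2(K,M[n])\to H^2(K,M^\bullet)\to H^1(K,M/M^n)\to H^3(K,M[n])$$
the middle map is reduction of $\eta$.

By Poitou--Tate duality (\cite{NSW}, Section~8.6), the last group is the sum of its analogues at the real places, and the first group surjects onto the corresponding sum. Hence $b$ comes from a pair $(\cG,\eta)$ which agrees at the real places with the pairs given by the local lifts. By Prop.~\ref{propmono}, the class $(n,\eta)$ belongs to a twisted space. In a suitable orthonormal basis this space gives the required lift.

For the last claim we show that every involution $(b,\tau)\in\Out(\bar S)$ lifts to an involution. If $M/M^n$ has odd order, then $(b,\tau)$ is conjugate to $\tau$, which lifts. Otherwise $n$ is even and $q$ is odd. Since $\bar S$ is not exceptional, $\tau$ is then trivial or equal to $x\mapsto\bar x$. In the second case take ${\rm diag}(\tilde b,1,\dots,1)\tau$, where $\tilde b\in M$ lifts $b$. In the first case $b$ is the element of order two. If $-1\notin M^n$, take ${\rm diag}(-1,1,\dots,1)$. Otherwise $b$ is the class of $\zeta^{n/2}$ for a generator $\zeta$ of $M$, and we take $n/2$ diagonal blocks $\left(\begin{smallmatrix}0&1\\-\zeta&0\end{smallmatrix}\right)$.\Endproof

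\begin{rem}\label{remreal}
The real condition cannot be dropped. Let $\epsilon=1$, let $q=q_0^2$ be odd, and let $n\equiv2\bmod4$. Let $\tau$ be the field automorphism of order two and $b\in M/M^n$ the element of order two. By Hilbert~90, all involutions in ${\rm PGL}_n(\FF_q)\tau$ are conjugate to $\tau$ under ${\rm PGL}_n(\FF_q)$. Their first coordinates in $\Out(\bar S)$ are therefore $(q_0-1)$-th powers, which have odd order. So $(b,\tau)$ does not lift to an involution, and the corresponding embedding problem for $\QQ(i)/\QQ$ has no solution. By Matzat's theorem, $\PSL_n(\FF_q)$ then has no GAR-realization over $\QQ$. The familiar model for this is the nonsplit extension $M_{10}$ of $\PSL_2(\FF_9)$.
\end{rem}

\begin{cor}\label{corcomp}
Let $K$ be a global field, and let $G$ be a finite group whose composition factors are groups $\PSL_n(\FF_q)$ or $\PSU_n(\FF_q)$ with $n\ge n_0(q)$, for varying $q$. If $K$ has a real place, assume that none of them is exceptional. Then every finite embedding problem over $K$ with kernel $G$ has a proper solution. In particular, $G$ is a Galois group over $K$.
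\end{cor}
\proof By induction we may assume that $G=\bar S^r$ is a minimal normal subgroup of $E$. Let $K_1/K$ be the extension of degree $r$ given by the stabilizer of one factor. The outer action on $G$ is induced from an outer action of $G_{K_1}$ on $\bar S$. The latter lifts to a regular action by Thms.~\ref{thmsimple} and \ref{thmmain}. The induced action on $G$ gives a weak solution. It is regular, since the Weil restriction of a geometrically connected torsor over an open subset of $\PP^1_{K_1}$ is a geometrically connected torsor over a $K$-rational variety. Now apply Hilbert's irreducibility theorem.\Endproof

\section{Appendix: Determinants of monomial spaces}

We prove Prop.~\ref{propmono}. The group $M$ is written additively, except when its elements act as scalars. If $\delta=0$, then every class of positive rank is a sum of classes of rank one. This is case (i).

For a finite separable extension $F/K$, let $\sgn_F:G_K\to\{\pm1\}\to M$ be the sign of its permutation representation. Define
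$$\Cor:P(F)\to P(K),\qquad(N,\eta)\mapsto([F:K]N,\ \Cor\eta+N\sgn_F).$$
The formula for the determinant of a block monomial matrix gives $[\Ind_{F/K}V]=\Cor[V]$. So $\Cor$ preserves monomial classes.

\subsection{Local fields}

\begin{lem}\label{lemreal}
Let $K=\mathbb R$ and $\delta\ne0$. Then the class of every twisted space is a multiple of the class induced from a twisted line over $\mathbb C$.
\end{lem}
\proof The number $q$ is odd and all ranks are even. It suffices to show that the class of a twisted space $V$ depends only on its rank $N$. Let $g\in\cG$ lift complex conjugation. If $\epsilon=1$, $q=q_0^2$ and $a(g)$ acts on $M$ as $\pm q_0$, then $H^2(\mathbb R,M)=0$. So $a(g)$ is trivial or equal to $x\mapsto\bar x$.

In the first case $g^2=\zeta$ is a nonsquare in $M$. The eigenvalues of $g$ over $\overline\FF_p$, counted with multiplicity, are stable under $\mu\mapsto\mu^{\epsilon q}$. This map interchanges $\pm\sqrt\zeta$. So $\det g=(-\zeta)^{N/2}$.

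In the second case $g^2=-1$, and $h(v,gv)=\overline{h(gv,g^2v)}=-h(v,gv)$ for all $v$. So $V$ is an orthogonal sum of planes with orthonormal bases $v,gv$.\Endproof

\begin{lem}\label{lemlocal}
There is a constant $N_1$ such that, over a nonarchimedean local field $K$, every class of rank at least $N_1$ is monomial.
\end{lem}
\proof We use induction on the order $e$ of $\delta$, which divides $m$. The case $e=1$ is done. Let $\ell$ be a prime divisor of $e$. It differs from the characteristic of $K$. We claim that there are extensions $F_1,F_2$ of degree $\ell$, over which $\delta$ has order $e/\ell$, such that
\begin{equation}\label{eqcor}P(K)=\Cor P(F_1)+\Cor P(F_2).\end{equation}
Granting this, write a given class as $\Cor x_1+\Cor x_2$. Choose $y_i\in P(F_i)$ of rank $e/\ell$. Since $m(\Cor y_1-\Cor y_2)=0$, we may change $(x_1,x_2)$ by multiples of $(my_1,-my_2)$, and so make the two ranks differ by at most $m^2$. If the given rank is large, then both are large, and the induction hypothesis applies.

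To prove the claim, let $M'$ be the Cartier dual of the $\ell$-primary part of $M$. By Tate duality, the $\ell$-part of $H^2(K,M)$ is dual to $M'(K)$. Hence $M'(K)\neq0$, and $M'[\ell]=\ZZ/\ell$ has trivial action. If $M'(K)=M'$, put $\chi_0=0$. If $M'(K)=M'[\ell^j]\ne M'$, let $\chi_0\in H^1(K,\ZZ/\ell)$ be the character through which $G_K$ acts on $M'[\ell^{j+1}]$. In both cases $\chi_0$ generates the kernel of
$$\iota:H^1(K,\ZZ/\ell)\to H^1(K,M').$$

Let $F/K$ be of degree $\ell$ and not the field of $\chi_0$. Then $M'(F)=M'(K)$. Restriction on $H^2$ is dual to the norm, which is multiplication by $\ell$ on this group. So $\delta$ has order $e/\ell$ over $F$, and $\Cor P(F)$ contains classes of every rank occurring in $P(K)$. It remains to obtain all of $H^1(K,M)$. The cokernel of corestriction on $H^1$ is killed by $\ell$, and it is dual to
$$J_F=\ker\big(H^1(K,M')\to H^1(F,M')\big).$$

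If $\mu_\ell\not\subset K$, let $F_1=F_2=F$ be obtained by adjoining an $\ell$-th root of a uniformizer. The group $G_K$ acts on any $M'$-torsor through an $\ell$-group. As $F/K$ is not Galois, $G_F$ has the same image. Thus $J_F=0$.

Let now $\mu_\ell\subset K$, so that $\dim H^1(K,\ZZ/\ell)\ge2$. For the field $F$ of a character $\chi\notin\langle\chi_0\rangle$, inflation-restriction gives $J_F=\langle\iota\chi\rangle$. If $\chi_0=0$, the fields of two independent characters satisfy $J_{F_1}\cap J_{F_2}=0$, and we are done.

If $\chi_0\neq0$, let $F_i$ be the field of $\chi_i$, where $\chi_1\notin\langle\chi_0\rangle$ and $\chi_2=\chi_1+\chi_0$. Choose $y_i$ as above and write $\Cor y_i=(e,\eta_i)$. The reduction $\bar\eta_i$ of $\eta_i$ is a homomorphism $G_K\to M/\ell M\simeq\ZZ/\ell$. The group $\Cor H^1(F_1,M)$ is the annihilator of $\iota\chi_1$ and has index $\ell$. So \eqref{eqcor} follows if $(\bar\eta_1-\bar\eta_2)\cup\chi_1\ne0$. This is a consequence of the two relations
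\begin{equation}\label{eqcup}\bar\eta_1\cup\chi_1=\bar\eta_2\cup\chi_2,\qquad\bar\eta_2\cup\chi_0\ne0.\end{equation}

For the first relation, note that $\ell^2\mid m$, so signs vanish in $M/\ell M$. Inducing the reduction of $y_i$ gives a homomorphism $\cG\to\FF_\ell[\ZZ/\ell]\rtimes\ZZ/\ell$. Divide the group ring by the square of its augmentation ideal. The target becomes the Heisenberg group of order $\ell^3$, and the two abelian coordinates of the homomorphism are $\bar\eta_i$ and $\chi_i$. An element $x\in M$ maps to $(e/\ell)\bar x$ times the norm element, that is, to the central element $\binom\ell2(e/\ell)\bar x$. The class of the Heisenberg extension is the cup product of the coordinates. Therefore
$$\bar\eta_i\cup\chi_i=\tbinom\ell2(e/\ell)\,\bar\delta,$$
where $\bar\delta$ is the reduction of $\delta$. This is independent of $i$.

Suppose that $\bar\eta_2\cup\chi_0=0$. By duality, $\bar\eta_2$ lifts to $H^1(K,M)$. Subtract a lift from $\eta_2$ and divide by $\ell$. The result is a crossed homomorphism $\cG\to M/M[\ell]$ which restricts on $M$ to $e/\ell$ times the projection. So $(e/\ell)\delta$ vanishes in $H^2(K,M/M[\ell])$. But $H^2(K,M)\to H^2(K,M/M[\ell])$ is injective: on $\ell$-parts it is dual to the inclusion $(\ell M')(K)\subset M'(K)$, which is an equality since $M'(K)\ne M'$. This contradicts the definition of $e$ and proves \eqref{eqcup}.\Endproof

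\subsection{Global fields} (\cite{NSW})
Put $N_0=\max(N_1,5)$. Let $x=(N,\eta)$ be as in Prop.~\ref{propmono}(ii), with $\eta$ a fixed crossed homomorphism. By the two lemmas and case (i), the class $x$ is monomial at every place. We globalize with an extension whose Galois group is the full symmetric group, as in the Hasse norm principle of Voskresenski\u\i\ and Kunyavski\u\i\ (see \cite{Vo}).

{\it The obstruction.} Let $L$ be an \'etale algebra of degree $N$, given by $\pi:G_K\to\Sym(N)$. Consider the pairs $(u\,a(g),g)\in\GaU_N\times\cG$, where $u$ is monomial with permutation $\pi(g)$ and determinant $\eta(g)$. Modulo the diagonal copy of $M$, they form an extension of $G_K$ by the kernel $M_L$ of the sum map $M^{\oplus N}\to M$. Its class
$$o(L)\in H^2(K,M_L)$$
vanishes if and only if $x$ is induced from a twisted line over $L$. The same holds over each completion. In characteristic $r>0$ these cohomology groups have no $r$-torsion, so we discard the $r$-primary part of $M$.

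Choose an open normal subgroup of $\cG$ which meets $M$ trivially and on which $a$ and $\eta$ are trivial. Its image in $G_K$ belongs to a finite Galois extension $K'/K$. We may assume that $K'$ contains all $4m$-th roots of unity in $K_s$. Let $\Sigma$ consist of the archimedean places and the places ramified in $K'$.

For $v\notin\Sigma$, the extension $\cG$ has a section over $K_v$ along which $\eta$ becomes an unramified class $\eta_v$. Then $o(L)$ vanishes at $v$ if and only if
$$\eta_v-\sgn_L\in\Cor H^1(L_v,M).$$
If $L=K(\theta)$, where $\theta$ has minimal polynomial $f$, then the discriminant of $f$ is $\pm N_{L/K}f'(\theta)$. So $\sgn_L$ is a corestriction up to the Kummer class of $\pm1$, which is unramified at $v$. (In characteristic two the sign has been discarded.) Corestriction on $H^1$ is surjective for finite fields. Hence $o(L)$ vanishes at $v\notin\Sigma$ if $L_v$ has an unramified factor. It also vanishes if $v$ splits completely in $K'$, since we can then take $\eta_v=0$, and the Kummer class is trivial.

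{\it The choice of $L$.} At each $v\in\Sigma$ prescribe an algebra $L_v$ for which the local obstruction vanishes. For each cycle type in $\Sym(N)$, add to $\Sigma$ a place which splits completely in $K'$, and prescribe there the unramified algebra of this type. Let $v_0\notin\Sigma$ be one more place which splits completely in $K'$.

We use strong approximation away from $v_0$ to find $f=X^N+a_1X^{N-1}+\dots+a_N$ which defines the prescribed algebras at $\Sigma$, and which at all $v\notin\Sigma\cup\{v_0\}$ is integral and has a simple root over the algebraic closure of the residue field. First choose $a_{N-1}\ne0$. At the finitely many such $v$ where it is not a unit, require $f\equiv X^N+X^{N-1}$. The monic polynomials without a simple root form a closed set of dimension at most $N/2<N-2$. So we can choose $a_1,\dots,a_{N-2}$ such that $f$ has a simple root for every value of $a_N$ in the algebraic closure of $K$. This remains true modulo $v$, with finitely many exceptions. At the exceptional places not yet dealt with, require $a_N\equiv0$, which makes $0$ a simple root. Finally choose $a_N$.

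For $L=K[X]/(f)$, the class $o(L)$ now vanishes at every place. Moreover $\pi(G_{K'})$ meets every conjugacy class of $\Sym(N)$, and so equals $\Sym(N)$.

{\it The local-global principle.} By Poitou--Tate duality, it remains to show that every locally trivial class in $H^1(K,M_L')$ is zero, where $M_L'$ is the Cartier dual of $M_L$. By Chebotarev's theorem such a class is inflated from $\Gal(K'/K)\times\Sym(N)$. It is therefore enough to prove that
$$H^0(\Sym(N),M_L')=H^1(\Sym(N),M_L')=0.$$
As a $\Sym(N)$-module, $M_L'$ is the quotient of $I^{\oplus N}$ by the diagonal, where $I$ is cyclic with trivial action. By Shapiro's lemma, the required vanishing follows from the bijectivity of restriction
$$H^i(\Sym(N),I)\to H^i(\Sym(N-1),I)\qquad(i\le2).$$
For $N\ge5$ this is Nakaoka's stability theorem \cite{Na}. Hence $o(L)=0$, and Prop.~\ref{propmono} is proved.\Endproof

\end{document}
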